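# A derived wall-crossing theorem for quasimaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the $K$-theoretic quasimap wall-crossing formula of Zhang and Zhou to the derived category, for all GIT targets and all genera. The equality of classes becomes a finite filtration, and the mirror map becomes an explicit complex on the inertia stack. The filtration exists for every coherent complex on the stack of semistable quasimaps. We deduce an integral wall-crossing formula, wall-crossing for virtual $\chi_y$ and elliptic genera, and isomorphisms of cohomology groups for complete intersections of low degree. For orbifolds the formula contains fractional powers of $q$, and an example shows that they cannot be omitted.

## 1. Introduction

### 1.1. Setting

We work over $\mathbb C$, in the setting of [ZZ]. Thus $W$ is an affine variety with lci singularities, $G$ is a reductive group acting on $W$, and $\theta$ is a character such that $W^s=W^{ss}$ is smooth and nonempty. Put $X=[W^{ss}/G]$. As in [ZZ], we assume that the affine quotient is a point.

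After replacing $\theta$ by a multiple, its invariant sections define a map $[W/G]\to[\mathbb A^{N+1}/\mathbb G_m]$. Composing with this map and passing to the coarse curve turns a quasimap to $X$ into a quasimap to $\mathbb P^N$. This operation, denoted $\iota$, preserves degrees and lengths of base points [Zho, §1].

Curves are twisted curves with trivialized gerbe markings. So we have evaluation maps $\mathrm{ev}_i$ to the inertia stack $IX$ and orbifold cotangent lines $\tilde L_i$. The coarse cotangent line is $L_i=\tilde L_i^{\,r}$, where $r$ is the order of the marking. Let $\varpi:IX\to\bar IX$ be the rigidification.

Stacks, fibre products and functors are derived unless we say otherwise. We write $D(Z)$ for the bounded coherent derived category of $Z$.

Fix a wall $1/e$, with $e\in\mathbb Z_{>0}$. Fix $g,n,\beta$ such that $d=\deg\beta$ satisfies
$$2g-2+n+d/e>0.$$
Take $\epsilon_-<1/e<\epsilon_+$ close to $1/e$. Let $Q^\pm=Q^\pm_{g,n}(\beta)$ be the derived stacks of $\epsilon_\pm$-stable quasimaps to $X$, and put $B=Q^{\epsilon_-}_{g,n}(\mathbb P^N,d)$.

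Throughout, $\vec\beta=(\beta',\gamma_1,\dots,\gamma_k)$ runs over ordered decompositions of $\beta$ with $\deg\gamma_i=e$. Put
$$\varphi_k=(b_k\,c\,\iota,\ \mathrm{ev}_1,\dots,\mathrm{ev}_n):Q^\pm_{g,n+k}(\beta')\longrightarrow B\times(IX)^n,\qquad \varphi=\varphi_0 .$$
Here $c$ contracts rational tails of degree $e$ to base points, and $b_k$ turns the last $k$ markings into base points of length $e$.

### 1.2. Previous results

Zhou [Zho] proved the wall-crossing formula in Chow groups conjectured by Ciocan-Fontanine and Kim. Equivariant and twisted cohomological versions are in [GZZ].

The main theorem of Zhang and Zhou [ZZ, Theorem 1.1] is the identity
$$\varphi_*[\mathcal O^{\rm vir}_{Q^-}]=\sum_{k\ge0}\Big(\sum_{\vec\beta}\varphi_{k*}\Big([\mathcal O^{\rm vir}_{Q^+_{g,n+k}(\beta')}]\prod_{i=1}^k\mu^{ZZ}_{\gamma_i}(L_{n+i})\Big)\Big)^{S_k}.\tag{1}$$
It is stated $S_n$-equivariantly, with rational coefficients, after pushing forward to $B\times(\bar IX)^n$. Here $\mu^{ZZ}_\gamma=[(1-q)I_\gamma]_+\in K(\bar IX)_{\mathbb Q}[q^{\pm1}]$, and $[\ ]_+$ denotes the Laurent polynomial part. They also allow twists built from index bundles.

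Two results go beyond (1), both for the target $\mathbb P^N$.

* Kern, Mann, Manolache and Picciotto [KMMP] prove that the contraction from stable maps to quasimaps pushes the derived structure sheaf forward to the derived structure sheaf. There are no correction terms in this case.
* Stephens [St] constructs a good moduli space and $\Theta$-stratifications on the wall. Non-abelian localization then gives an identity of Euler characteristics for every perfect complex. She lists as future work an explicit formula in terms of quasimap invariants, and the extension to general and orbifold targets.

I know of no earlier derived version of (1) with correction terms.

### 1.3. New results

Write $A\rightsquigarrow A'$ if $A$ has a finite filtration with associated graded $A'$. This means that there are maps $0=A_0\to\dots\to A_m=A$ whose cones have direct sum $A'$. Exact functors preserve such filtrations, and filtrations of the cones refine them.

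For a locally closed subset $Z$, let $\Gamma_Z$ be local cohomology with supports in $Z$. If $Z$ is open, this is restriction followed by direct image.

Let $\mathcal Q=\mathcal Q_{g,n}(\beta)$ be the Artin stack of quasimaps for which $\omega_{\log}\otimes L_\theta^{\epsilon_+}$ is positive and all base points have length at most $e$. A *tail* is a smooth rational component of degree $e$ whose only special point is a node. It is *constant* if it contains a base point of length $e$. Then $Q^-\subset\mathcal Q$ is the open locus without tails, and $Q^+\subset\mathcal Q$ is the open locus without base points of length $e$.

Let $\nu_k:\mathcal Q_k\to\mathcal Q$ be the stack of quasimaps with $k$ distinct ordered tails, and let $\mathcal N_i$ be the conormal line of the $i$-th node (see §2.2). For $j\in\mathbb Z^k$ put $\mathcal N^j=\bigotimes_i\mathcal N_i^{j_i}$. Let $Z_j\subset\mathcal Q_k$ be the locally closed locus where

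* every base point of length $e$ lies on one of the $k$ chosen tails, and
* the $i$-th tail is constant whenever $j_i\ge0$.

**Theorem A.** *Let $f:\mathcal Q\to Y$ be any morphism to a separated Deligne–Mumford stack of finite type, and let $F\in D(\mathcal Q)$ be arbitrary. The complexes*
$$W_j(F)=(f\nu_k)_*\,\Gamma_{Z_j}(\nu_k^*F\otimes\mathcal N^j)$$
*lie in $D(Y)$, all but finitely many of them vanish, and*
$$f_*(F|_{Q^-})\ \rightsquigarrow\ \bigoplus_{k\ge0}\Big(\bigoplus_{j\in\mathbb Z^k}W_j(F)\Big)^{S_k}.$$
*There is one graded piece for each $S_k$-orbit of $j$. The piece with $k=0$ is $f_*(F|_{Q^+})$. The filtration is $S_n$-equivariant if $f$ and $F$ are.*

For $\deg\gamma=e$, let $\mathcal T_\gamma$ be the stack of one-pointed quasimaps of class $\gamma$ with smooth rational domain. Let $\mathcal S\subset\mathcal T_\gamma$ be the closed locus with a base point of length $e$. Its complement is $Q^+_{0,1}(\gamma)$. Let $\tilde L$ be the orbifold cotangent line, and let $\check{\mathrm{ev}}:\mathcal T_\gamma\to IX$ be evaluation followed by inversion of the band.

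Define the *mirror complex*
$$M_\gamma=\bigoplus_{j<0}\check{\mathrm{ev}}_*(\tilde L^j)\,\tilde q^{\,j}\ \oplus\ \bigoplus_{j\ge0}\check{\mathrm{ev}}_*\Gamma_{\mathcal S}(\tilde L^j)\,\tilde q^{\,j}.\tag{2}$$
The variable $\tilde q$ records the grading. We put $q=\tilde q^{\,r}$ on the sector of $IX$ of order $r$. We write $M_\gamma(\tilde L_i)$ for the result of pulling back by $\mathrm{ev}_i$ and substituting $\tilde L_i$ for $\tilde q$.

**Theorem B.** *The sum (2) is finite, its terms lie in $D(IX)$, and $S_n$-equivariantly on $B\times(IX)^n$,*
$$\varphi_*\mathcal O_{Q^-}\ \rightsquigarrow\ \bigoplus_{k\ge0}\Big(\bigoplus_{\vec\beta}\varphi_{k*}\Big(\mathcal O_{Q^+_{g,n+k}(\beta')}\otimes\bigotimes_{i=1}^kM_{\gamma_i}(\tilde L_{n+i})\Big)\Big)^{S_k}.\tag{3}$$
*Rationally, the class $\mu_\gamma=[M_\gamma]\in K(IX)[\tilde q^{\pm1}]$ equals $[(1-q)\hat I_\gamma]_+$, where $\hat I$ is the unrigidified $I$-function (8). Moreover $\varpi_*\mu_\gamma=\mu_\gamma^{ZZ}$.*

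Tensor factors are permuted with the Koszul sign rule. The equivariant class of a tensor power depends only on the class of the factor; this is Atiyah's power operation [At], and it is the meaning of the insertions in (1). We obtain the following consequences.

1. Taking classes in (3) gives a wall-crossing formula with **integer** coefficients. When $X$ is a variety, tensoring it with $\mathbb Q$ gives (1).
2. There is a **spectral sequence** converging to $H^*(Q^-,\mathcal O)$ whose first page is
$$\bigoplus_k\Big(\bigoplus_{\vec\beta}H^*\big(Q^+_{g,n+k}(\beta'),\textstyle\bigotimes_iM_{\gamma_i}(\tilde L_{n+i})\big)\Big)^{S_k}.$$
3. The same statements hold for twists by the **virtual tangent complex**, including the virtual $\chi_y$ and elliptic genera (§6).
4. For complete intersections of low degree, $\varphi_*\mathcal O_{Q^-}\cong\varphi_*\mathcal O_{Q^+}$ in the derived category (Corollary 7). This extends the theorem of [KMMP].
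5. For orbifolds, $\varpi_*$ discards the fractional powers of $q$ in $\mu_\gamma$. Proposition 8 shows that they are needed, so (1), as stated in the arXiv version of [ZZ], requires this correction for orbifold targets.

The proof uses no master space. It rests on an explicit local model of the wall and on two filtrations.

Several ingredients have precedents. The stack $\mathcal Q$ appears in [Zho] and, for $\mathbb P^N$, in [St]. Bounding the weights of local cohomology is the method of Teleman [Te] and Halpern-Leistner [HL]. The local model is related to the weighted blow-ups of Mustaţă and Mustaţă [MM]. The full orbifold $K$-group is used as a state space by M. Zhang [Zha], who computes the $I$-functions of toric stacks.

## 2. Preliminaries

### 2.1. Standard facts

We use the following results.

* The stacks of $\epsilon$-stable quasimaps are proper Deligne–Mumford stacks with perfect obstruction theories [CCK, Theorem 2.7].
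* Prestable quasimaps form an open substack of a derived mapping stack, which is algebraic [HLP]. It is quasi-smooth. On the stable loci, the class of its structure sheaf is the virtual structure sheaf ([MR, §5], [Kh, §6]).
* For stacks of finite type over $\mathbb C$ with affine stabilizers, direct image commutes with colimits and satisfies base change and the projection formula. Proper Deligne–Mumford morphisms preserve $D$. See [Kh, §1].

Also $\Gamma_ZF=F\otimes\Gamma_Z\mathcal O$ and $\Gamma_Z\Gamma_{Z'}=\Gamma_{Z\cap Z'}$, and $\Gamma_Z$ commutes with pullback.

**Lemma 1.** *The morphism $\iota$ from prestable quasimaps to $X$ of class $\beta$ to prestable quasimaps to $\mathbb P^N$ is proper and Deligne–Mumford.*

*Proof.* Map $Q^{0+}_{g,n+m}(\mathbb P^N,d)$ to the target by forgetting the last $m$ markings without stabilizing. These maps are smooth, and they are jointly surjective as $m$ varies. The base change of the source is the open and closed substack of $Q^{0+}_{g,n+m}(X,\beta)$ where the last $m$ markings are untwisted. So the base change of $\iota$ is a morphism between proper Deligne–Mumford stacks. ∎

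Let $\mathcal P$ be the analogue of $\mathcal Q$ for the target $\mathbb P^N$. Then $\mathcal Q=\iota^{-1}(\mathcal P)$.

### 2.2. Tails

Let $\mathfrak M$ be the smooth stack of twisted curves whose components are weighted by degrees and which satisfy the positivity condition defining $\mathcal Q$.

A tail can only specialize to a tail. Indeed, in a rational tree of degree $e$ attached at one node, each leaf has degree at least $e$, and there is no bridge of degree $0$. So the tree is irreducible.

Hence, smooth-locally on $\mathfrak M$, the smoothing parameters $\tau_1,\dots,\tau_m$ of the nodes of the tails are part of a coordinate system. The stack $\mathfrak D_k$ of curves with $k$ distinct ordered tails is locally the disjoint union of the loci $\{\tau_{i_1}=\dots=\tau_{i_k}=0\}$.

Let $\mathcal N_1,\dots,\mathcal N_k$ be the corresponding conormal lines on $\mathfrak D_k$, and put $\mathcal Q_k=\mathcal Q\times_{\mathfrak M}\mathfrak D_k$. If the $i$-th node has order $r_i$, its coarse smoothing parameter is $t_i=\tau_i^{r_i}$. Let $\Delta\subset\mathfrak M$ be the Cartier divisor with local equation $\prod t_i$.

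A twisted curve with a trivialized gerbe at a separating node is the same as a pair of curves with trivialized markings of equal order. A map from it is a pair of maps that agree on the gerbe ([AGV, §5.2 and Appendix A]). So gluing gives a morphism
$$\mathrm{gl}_k:\ \coprod_{\vec\beta}\mathcal Q_{g,n+k}(\beta')\times_{(IX)^k}\prod_{i=1}^k\mathcal T_{\gamma_i}\ \longrightarrow\ \mathcal Q_k\xrightarrow{\ \nu_k\ }\mathcal Q\tag{4}$$
whose first arrow is a $\prod\mu_{r_i}$-gerbe. Pullback followed by direct image along this gerbe is the identity. The line $\mathcal N_i$ pulls back to $\tilde L_{n+i}\boxtimes\tilde L$.

### 2.3. The contraction

We recall the morphism $c:\mathcal P\to B$; compare [To], [KMMP], [St]. The stack $\mathcal P$ is open in the total space of $(\pi_*L)^{\oplus N+1}$ over the smooth stack of pairs $(C,L)$, where $\pi$ is the universal curve.

Over the stack of pairs, let $\kappa:C\to C'$ contract the tails, and let $E\subset C$ be the Cartier divisor that they sweep out. The bundle $L(eE)$ has degree $0$ on the tails, so $L(eE)=\kappa^*L'$ for a line bundle $L'$. The map $\pi_*L\to\pi_*L(eE)=\pi'_*L'$ defines $c$.

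Each tail becomes a base point of length exactly $e$. On the other components the degree of $\omega_{\log}^e\otimes L$ is unchanged and positive. So $c$ lands in $B$. In particular, $\varphi_k$ is defined on all of $\mathcal Q_{g,n+k}(\beta')$.

Suppose that $C$ is obtained by attaching $k$ tails to $C_0$ at $x_{n+1},\dots,x_{n+k}$. Then $E$ restricts on $C_0$ to the tail divisor of $C_0$ plus $\sum x_{n+i}$, and $\pi_*L(eE)\to\pi_*(L(eE)|_{C_0})$ is an isomorphism. So the map defining $c$ factors through $\pi_*(L|_{C_0})$, and the second factor is the map defining $b_kc$. Therefore
$$\varphi\circ\mathrm{gl}_k=\varphi_k\circ\mathrm{pr}\tag{5}$$
$S_n\times S_k$-equivariantly, where $\mathrm{pr}$ is the projection to $\mathcal Q_{g,n+k}(\beta')$.

## 3. A local model of the wall

In this section all stacks are classical truncations. Let $\alpha=(p,w)$ run over the pairs with $0\le p\le N$ and $1\le w\le e$, other than $(0,1)$. Put $w_\alpha=w$. Let $\mathbf 1_i$ be the standard basis of $\mathbb Z^m$.

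**Proposition 2.** *Every closed point of $B$ has an affine étale neighbourhood $U$ such that*
$$\mathcal P\times_BU\cong[\operatorname{Spec}A/\mathbb G_m^m],\qquad A=\mathcal O(U)[t_i,b_{i\alpha}]\big/\big(a_{i\alpha}-t_i^{w_\alpha}b_{i\alpha}\big).$$
*Here $1\le i\le m$, $a_{i\alpha}\in\mathcal O(U)$, $\deg t_i=-\mathbf 1_i$ and $\deg b_{i\alpha}=w_\alpha\mathbf 1_i$. Write $b_i=(b_{i\alpha})_\alpha$. At each point:*

1. *The tails correspond bijectively to the $i$ with $t_i=0$, and $t_i$ is the smoothing parameter of the node.*
2. *The base points of length $e$ correspond bijectively to the $i$ with $b_i=0$. The $i$-th one lies on the $i$-th tail if $t_i=0$, and on no tail otherwise.*

*Proof. Step 1: coordinates.* Let $(C',L',s')$ be the universal quasimap over an étale neighbourhood $U$. Let $y_1,\dots,y_m$ be the base points of length $e$ in the given fibre. After a general linear change of coordinates on $\mathbb P^N$, the section $s'_0$ vanishes to order exactly $e$ at each $y_i$.

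Choose a neighbourhood $V_i$ of $y_i$ in the smooth unmarked locus, a trivialization of $L'$ on $V_i$, and an étale coordinate $z:V_i\to\mathbb A^1_U$. We may assume that $\partial_z^es'_0$ is invertible on $V_i$. Then $\{\partial_z^{e-1}s'_0=0\}$ is étale over $U$.

After refining $U$ and shrinking the $V_i$, this locus is a section $\sigma_i$, and $V_i$ misses the other sections. Translating $z$ and shrinking again, we arrange that $\sigma_i=\{z=0\}$.

The base points of length $e$ form a closed subset of $C'$. After shrinking $U$, they all lie in $\bigcup V_i$, and hence on the $\sigma_i$. Taylor expansion on $V_i$ gives
$$s'_p=\sum_{w=1}^ea_{ipw}z^{e-w}+z^eh_{ip},\qquad a_{ipw}\in\mathcal O(U).$$
Here $a_{i01}=0$, and $h_{i0}$ is invertible along $\sigma_i$. This defines $A$.

*Step 2: a family.* For functions $\eta,t$ on the base, let $V_i(\eta,t)\subset V_i\times\mathbb P^1$ be given by the homogenization of the equation $z-\eta=t\xi$. Here $\xi$ is the affine coordinate on $\mathbb P^1$. This family is pulled back from the blow-up of $V_i\times\mathbb A^1_t$ along $\{z-\eta=t=0\}$, where $E$ is the exceptional divisor. So the canonical section of $\mathcal O(E)$ is $t$ in the chart $\xi\ne\infty$, and $z-\eta$ in the chart $\xi\neq0$.

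Over $\operatorname{Spec}A$, replace each $V_i$ by $V_i(0,t_i)$ to obtain $\kappa:C\to C'$. Put $L=\kappa^*L'(-eE)$. In the chart $\xi\ne\infty$ define
$$s_p=\sum_{w=1}^eb_{ipw}\,\xi^{e-w}+\xi^eh_{ip},\qquad b_{i01}=0.\tag{6}$$
Then $\xi^{-e}s_p$ is regular in the other chart, so (6) defines a section of $L$. The relations in $A$ show that its image in $\kappa^*L'$ is $s'_p$. Hence it glues with $s'_p$ away from the $\sigma_i$.

Suppose $t_i=0$ at a point. On the $i$-th tail the $s_p$ are polynomials of degree at most $e$, and $s_0$ has degree exactly $e$. So the node is not a base point, and base points on the tail have length at most $e$. Since $s_0$ has no $\xi^{e-1}$ term, a base point of length $e$ can only be at $\xi=0$. It occurs exactly when $b_i=0$.

If $t_i\ne0$, then $\sigma_i$ is a base point of length $e$ exactly when all $a_{i\alpha}$ vanish, that is, when $b_i=0$.

The family is $\mathbb G_m^m$-equivariant. It therefore defines a morphism $\Phi:[\operatorname{Spec}A/\mathbb G_m^m]\to\mathcal P\times_BU$, and it has properties 1 and 2.

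*Step 3: $\Phi$ is an isomorphism.* It suffices to show that $\Phi$ is an equivalence on $R$-points for every finite local $\mathbb C$-algebra $(R,\mathfrak m)$. For then $\Phi$ is a smooth surjective monomorphism.

Fix $\operatorname{Spec}R\to U$. A lift to $\mathcal P$ consists of a contraction of tails $\kappa:C\to C'_R$ and sections $s_p$ of $\kappa^*L'(-eE)$ that map to $\kappa^*s'_p$. Tails can only lie over the $\sigma_i$. These data are local on $C'_R$, so we treat one $i$ at a time and drop it from the notation.

If there is no tail over $\sigma$, there is nothing to choose. This corresponds to $t\in R^\times$, and $R^\times$ acts simply transitively on the solutions $(t,b)$ with $t$ invertible.

Suppose there is a tail over the closed point $y$ of $\sigma$. Choose sections $\zeta_0,\zeta_1$ of $C$ through distinct smooth points of the tail. Put $\eta=z(\kappa\zeta_0)$ and $t=z(\kappa\zeta_1)-\eta$. Both lie in $\mathfrak m$.

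Knudsen [Kn, §2] proves that, over any base, contraction is an equivalence between stable $(l+1)$-pointed curves and stable $l$-pointed curves with an arbitrary extra section. Add auxiliary markings to make the curves stable. His theorem then gives a unique isomorphism $\kappa^{-1}V\cong V(\eta,t)$ over $V$ that takes $\zeta_0,\zeta_1$ to $\xi=0,1$. By uniqueness, another choice of $\zeta_0,\zeta_1$ changes $\xi$ by an affine transformation over $R$.

Near the tail, every section of $\mathcal O(-eE)$ has a unique expression
$$\sum_{w=1}^eb_w\xi^{e-w}+\xi^eh,\qquad b_w\in R,\quad h\in\mathcal O_{V,y}.$$
Indeed, $\mathcal O(-eE)$ has degree $e$ on the tail, so its higher direct image under $\kappa$ vanishes on the closed fibre. Thus $\kappa_*\mathcal O(-eE)$ is $R$-flat and commutes with reduction modulo $\mathfrak m$. The map $R^e\oplus\mathcal O_{V,y}\to(\kappa_*\mathcal O(-eE))_y$ is bijective modulo $\mathfrak m$, because there a section is a polynomial of degree at most $e$ on the tail and a function on $V$ that agree at the node. By flatness it is bijective.

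Write each $s_p$ in this form. On the closed tail, $s_0$ has degree exactly $e$. By Hensel's lemma, $\partial_\xi^{e-1}s_0$ vanishes along a unique section of the chart $\xi\ne\infty$. This section does not depend on the choice of $\xi$. Take it to be $\zeta_0$.

Then $b_{01}=0$. Since $s_0$ maps to $s_0'$, it follows that $\partial_z^{e-1}s'_0$ vanishes along $\kappa\zeta_0$. Hence $\kappa\zeta_0=\sigma$ and $\eta=0$. Comparing Taylor expansions gives $a_{pw}=t^wb_{pw}$ and shows that $s$ is given by (6).

Thus lifts together with a choice of $\zeta_1$ are the same as solutions $(t,b)$ with $t\in\mathfrak m$. The choices of $\zeta_1$ form a torsor under $R^\times$, which rescales $(t,b)$ with the stated weights. This is the required equivalence. ∎

By Lemma 1 and Proposition 2, $\mathcal Q$ is of finite type and has affine stabilizers.

There is a simpler model for $\mathcal T$ when the target is $\mathbb P^N$. Where $s_0$ does not vanish at the marking, there is a coordinate $\xi$, unique up to scaling, in which $s_0$ has no $\xi^{e-1}$ term. Making $s_0$ monic identifies this open substack with
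$$\big[\mathbb A^N\times\operatorname{Spec}\mathbb C[b_\alpha]\,/\,\mathbb G_m\big].\tag{7}$$
The projection to $\mathbb A^N\subset\mathbb P^N$ is evaluation, and $b_\alpha$ is a section of the $w_\alpha$-th power of the coarse cotangent line.

## 4. Weight estimates

Call a subset $Z$ of $\operatorname{Spec}A$ *standard* if it is defined by imposing, for each $i$, either $b_i=0$, or $b_i\ne0$, or no condition.

**Lemma 3.** *Let $R_0$ be a noetherian ring. Let $A$ be a $\mathbb Z^m$-graded $R_0$-algebra generated by elements $t_i,b_{i\alpha}$ of the degrees above, such that each $t_i^{w_\alpha}b_{i\alpha}$ comes from $R_0$. Let $P$ be a finitely generated graded $A$-module and let $Z$ be standard. There is an integer $a$ such that, for all $\delta\in\mathbb Z^m$:*

1. *The cohomology of $(\Gamma_ZP)_\delta$ is finitely generated over $R_0$.*
2. *If $Z$ imposes no condition on $b_i$ and $\delta_i\le-a$, then $t_i:(\Gamma_ZP)_\delta\to(\Gamma_ZP)_{\delta-\mathbf 1_i}$ is a quasi-isomorphism.*
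3. *If $Z$ imposes $b_i=0$ and $\delta_i\ge a$, then $(\Gamma_ZP)_\delta=0$.*

*Proof.* The functor $\Gamma_Z$ is a composite of commuting Čech operations, one for each index. Fix $i$, and use only the $i$-th grading. Let $R\subset A$ be generated by $R_0$ and the variables with other indices. The operations for the other indices involve only elements of $R$, which have degree $0$. So it suffices to prove 2 and 3 for the $i$-th operation alone.

The kernel and cokernel of $t_i$ on $P$ are finitely generated over $A/t_i$, hence over $R[b_i]$. So they vanish in very negative degrees. This proves 2.

Since $t_i^{w_\alpha}b_{i\alpha}\in R$, we have $A=R[t_i]+\sum_{l<e}t_i^lR[b_i]$. Therefore each truncation $P_{\ge s}$ is finitely generated over $R[b_i]$.

The quotient $P/P_{\ge s}$ is $b_i$-torsion and lives in degrees less than $s$. So $P$ and $P_{\ge s}$ have the same local cohomology along $\{b_i=0\}$ in degrees at least $s$. By Serre's finiteness and vanishing theorems, this local cohomology is finitely generated over $R$ in each degree and vanishes in large degrees. This proves 3.

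It also shows that each of the three possible $i$-th operations has finitely generated cohomology over $R$ in each degree. The ring $R$ is of the same kind as $A$, with one index fewer. So 1 follows by induction on $m$. ∎

To prove Theorem A we may replace $f$ by $(c\iota,f):\mathcal Q\to B\times Y$, since $B$ is proper. We do so from now on. Cover $B$ by finitely many charts $U$ as in Proposition 2.

On $\mathcal Q_U=\mathcal Q\times_BU$ the tails are labelled by $1,\dots,m$. So $\Delta$ splits into branches: we have $\mathcal O(\Delta)=\bigotimes\Lambda_i$, with sections $t_i$ of $\Lambda_i$. Over $U$, the stack $\mathcal Q_k$ is a disjoint union of closed substacks of $\mathcal Q_U$, indexed by the ordered $k$-element subsets of $\{1,\dots,m\}$. Standard subsets pull back to $\mathcal Q_U$.

**Lemma 4.** *Let $K\in D(\mathcal Q_U)$ and let $Z$ be standard. Put $K_\delta=f_*\Gamma_Z(K\otimes\bigotimes_i\Lambda_i^{-\delta_i})$. There is an integer $a$ such that, for all $\delta$:*

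1. *$K_\delta$ is bounded and coherent.*
2. *If $Z$ imposes no condition on $b_i$ and $\delta_i\le-a$, then $t_i:K_\delta\to K_{\delta-\mathbf 1_i}$ is an isomorphism. If moreover $K$ is supported on $\{t_i=0\}$, then $K_\delta=0$.*
3. *If $Z$ imposes $b_i=0$ and $\delta_i\ge a$, then $K_\delta=0$.*

*Proof.* The assertions are stable under shifts and extensions. So we may assume that $K$ is a coherent sheaf on the classical truncation.

The map $\mathcal Q_U\to(\mathcal P\times_BU)\times Y$ is proper, by Lemma 1 and the separatedness of $Y$. Push $K$ forward along it, using the projection formula. Over each of finitely many affine étale charts $Y'$ of $Y$, the cohomology sheaves of the result are finitely generated graded modules over $A\otimes\mathcal O(Y')$. Twisting by $\bigotimes\Lambda_i^{-\delta_i}$ and pushing forward to $U\times Y'$ takes the part of degree $\delta$.

Now apply Lemma 3. For the last assertion in 2, note that $t_i$ acts nilpotently on these modules. ∎

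## 5. Proof of Theorem A

**Finiteness.** Work over $U$, on an open and closed piece of $\mathcal Q_k$ where the labels and the orders $r_i$ of the chosen tails are constant. There are finitely many such pieces.

On such a piece, $Z_j$ is cut out by a standard subset. It imposes $b=0$ for the chosen tails with $j_i\ge0$, no condition for those with $j_i<0$, and $b\ne0$ for all other labels. Also, $\mathcal N_i^{r_i}$ is the inverse of the line bundle $\Lambda$ of the $i$-th chosen tail.

Apply Lemma 4 to the finitely many complexes $\nu_{k*}(\nu_k^*F\otimes\mathcal N^s)$ with $0\le s_i<r_i$. It shows that $W_j(F)$ is bounded and coherent, and that it vanishes as soon as some $|j_i|$ exceeds a fixed bound.

**First filtration: pole order along the tails.** The stack $Q^-$ is the complement of $\Delta$, so
$$f_*(F|_{Q^-})=\operatorname*{colim}_a f_*\big(F(a\Delta)\big).$$
By Lemma 4(2), the transition maps are isomorphisms for large $a$. Fix such an $a$, larger than the bound just found.

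On $\mathfrak M$, filter $\mathcal O(a\Delta)$ by the subsheaves
$$\mathrm{Fil}_p=\sum_j\tau^j\,\mathcal O,\qquad\text{summed over } -ar_i\le j_i\le0,\quad\sum_i|j_i|\le p.$$
They do not depend on the local equations $\tau_i$. Comparing monomials in $\mathbb C[\tau_1^{\pm1},\dots,\tau_m^{\pm1}]$ and using flat base change gives
$$\mathrm{Fil}_p/\mathrm{Fil}_{p-1}=\bigoplus_{\sum|j_i|=p}\tau^j\cdot\mathcal O/(\tau_i:j_i<0).$$
The summand indexed by $j$ is canonically the restriction of the line bundle $\tau^j\mathcal O$ to the stratum $\{\tau_i=0\text{ for }j_i<0\}$. That restriction is $\mathcal N^j$. Globally, the associated graded is therefore
$$\bigoplus_k\Big(\nu_{k*}\bigoplus_{-ar_i\le j_i<0}\mathcal N^j\Big)^{S_k}.$$

Pull this filtration back to $\mathcal Q$, tensor with $F$, and apply $f_*$. We get a finite filtration of $f_*(F|_{Q^-})$ with pieces $((f\nu_k)_*K)^{S_k}$. Here $K$ is the sum of the complexes $\nu_k^*F\otimes\mathcal N^j$ over one $S_k$-orbit of $j\in\mathbb Z_{<0}^k$, each taken on the components where $j$ lies in the stated range.

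**Second filtration: the number of base points of length $e$.** Fix such $k$ and $K$. Let $\Sigma_{\ge l}\subset\mathcal Q_k$ be the locus with at least $l$ base points of length $e$ off the chosen tails. It is closed by Proposition 2. Put $\Sigma_l=\Sigma_{\ge l}\setminus\Sigma_{\ge l+1}$. The complexes $\Gamma_{\Sigma_{\ge l}}K$ form a finite filtration of $K$ with graded pieces $\Gamma_{\Sigma_l}K$.

The map $\mathfrak D_{k+l}\to\mathfrak D_k$ is locally a disjoint union of closed immersions, each defined by $l$ of the $\tau_i$. Thicken each of them by using the equations $t_i^{a'}$ instead. The thickenings are canonical, so they glue. Let $\rho:\mathcal Q^{[a']}_{k,l}\to\mathcal Q_k$ be the base change of the resulting map.

Let $Z\subset\mathcal Q^{[a']}_{k,l}$ be the locus where the last $l$ tails are constant and no base point of length $e$ lies off the $k+l$ chosen tails.

*Claim. The locus $Z$ is open and closed in $\rho^{-1}(\Sigma_l)$. For large $a'$, the resulting map*
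$$(f\nu_k)_*\Gamma_{\Sigma_l}K\longrightarrow\big((f\nu_k\rho)_*\Gamma_Z\,\rho^*K\big)^{S_l}$$
*is an isomorphism.*

We check this over $U$, on the piece of $\mathcal Q_k$ where the chosen tails have a given set of labels $J$. There $\Sigma_l$ is the disjoint union of its open and closed subsets
$$\Sigma_I=\{\,b_i=0\text{ for }i\in I,\quad b_i\ne0\text{ for }i\notin I\cup J\,\},\qquad |I|=l,\quad I\cap J=\emptyset .$$
The quotient of $\mathcal Q_{k,l}^{[a']}$ by $S_l$ is the disjoint union, over the same sets $I$, of the derived zero loci $\{t_i^{a'}=0,\ i\in I\}$. On the piece indexed by $I$, the locus $Z$ is the preimage of $\Sigma_I$. This proves the first assertion.

It also shows that the map in the claim is the direct sum over $I$ of the direct images of the maps
$$\Gamma_{\Sigma_I}K\longrightarrow\Gamma_{\Sigma_I}\Big(K\otimes\bigotimes_{i\in I}\mathrm{cone}\big(\Lambda_i^{-a'}\xrightarrow{t_i^{a'}}\mathcal O\big)\Big).$$
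The cone of this map is an iterated extension of shifts of the complexes
$$\Gamma_{\Sigma_I}\Big(K\otimes\bigotimes_{i\in I'}\Lambda_i^{-a'}\Big),\qquad\emptyset\ne I'\subset I.$$
Their direct images vanish for large $a'$, by Lemma 4(3). This proves the claim.

Take $a'\ge a$. Filter the structure sheaf of the thickening of $\mathfrak D_{k+l}$ by the powers of its nilradical. The graded pieces are sums of the line bundles $\bigotimes_{i>k}\mathcal N_i^{j_i}$ with $0\le j_i<a'r_i$. On $\mathcal Q_{k+l}$ we have $Z=Z_j$ for every $j\in\mathbb Z_{<0}^k\times\mathbb Z^l_{\ge0}$.

Combining the two filtrations gives
$$f_*(F|_{Q^-})\rightsquigarrow\bigoplus_{k,l\ge0}\Big(\bigoplus_{j\in\mathbb Z^k_{<0}\times\mathbb Z^l_{\ge0}}W_j(F)\Big)^{S_k\times S_l}.$$
We have dropped the bounds on $j$, because the omitted terms vanish. Sorting the entries of $j\in\mathbb Z^{k+l}$ by sign identifies the right side with the one in Theorem A. Every construction above commutes with permutations of the markings. ∎

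## 6. Factorizable complexes

Call $F\in D(\mathcal Q)$ *factorizable* if there are

* $S_k$-equivariant complexes $F_k\in D(\mathcal Q_{g,n+k}(\beta'))$, with $F_0=F$, and
* finite graded sums $H_\gamma=\bigoplus_sH_{\gamma,s}\,\tilde q^{\,s}$, with $H_{\gamma,s}\in D(\mathcal T_\gamma)$,

such that, $S_k$-equivariantly,
$$\mathrm{gl}_k^*F\rightsquigarrow F_k\boxtimes H_{\gamma_1}(\tilde L_{n+1})\boxtimes\dots\boxtimes H_{\gamma_k}(\tilde L_{n+k}).$$
Define $M^H_\gamma$ by (2), with $H_\gamma\otimes\tilde L^j$ in place of $\tilde L^j$.

**Theorem 5.** *The complex $M_\gamma^H$ is a finite graded sum of objects of $D(IX)$. If $F$ is factorizable, then*
$$\varphi_*(F|_{Q^-})\rightsquigarrow\bigoplus_{k\ge0}\Big(\bigoplus_{\vec\beta}\varphi_{k*}\Big(F_k|_{Q^+_{g,n+k}(\beta')}\otimes\bigotimes_{i=1}^kM^H_{\gamma_i}(\tilde L_{n+i})\Big)\Big)^{S_k}.$$

*Proof.* The model (7) satisfies the hypotheses of Lemma 3, with $m=1$ and $t=0$. So the proof of Lemma 4 applies to $\check{\mathrm{ev}}:\mathcal T_\gamma\to IX$. Applying it to $H_{\gamma,s}\otimes\tilde L^j$ for $0\le j<r$ gives the first assertion.

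Now apply Theorem A with $f=\varphi$, and compute $W_j(F)$ on the gerbe (4). The preimage of $Z_j$ is
$$\coprod_{\vec\beta}Q^+_{g,n+k}(\beta')\times_{(IX)^k}\prod_iT_i,$$
where $T_i=\mathcal T_{\gamma_i}$ if $j_i<0$ and $T_i=\mathcal S$ if $j_i\ge0$.

Refine the filtration using that of $\mathrm{gl}_k^*F$. By (5), we may push forward along $\mathrm{pr}$ first. This map is a base change of $\prod\check{\mathrm{ev}}$. Base change, the Künneth formula and the projection formula give
$$W_j(F)\rightsquigarrow\bigoplus_{\vec\beta}\varphi_{k*}\Big(F_k|_{Q^+_{g,n+k}(\beta')}\otimes\bigotimes_i\big(\check{\mathrm{ev}}_*\Gamma_{T_i}(H_{\gamma_i}\otimes\tilde L^{j_i})\,\tilde q^{\,j_i}\big)(\tilde L_{n+i})\Big),$$
compatibly with permutations. Sum over a finite $S_k$-stable set of $j$ outside which both sides vanish, and take invariants. ∎

Taking $F$, $F_k$ and $H$ to be structure sheaves proves (3). Here are further examples.

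**Descendants.** The insertions $\bigotimes_{i\le n}\mathrm{ev}_i^*V_i\otimes\tilde L_i^{a_i}$, with $V_i\in D(IX)$, are factorizable with $H=\mathcal O$. Tensor products of such examples and of those below are again factorizable.

**Multiplicative twists.** Consider a system of perfect complexes $E_k$ on the stacks $\mathcal Q_{g,n+k}(\beta')$, with $E=E_0$. Call it *additive* if there is a graded perfect complex $E_{\mathcal T}$ on the $\mathcal T_\gamma$ such that, equivariantly,
$$\mathrm{gl}_k^*E\rightsquigarrow E_k\oplus\bigoplus_iE_{\mathcal T}(\tilde L_{n+i}).$$
Shifts and duals of additive systems are additive. There are two basic examples.

* The index complex $\pi_*u^*V$, where $V$ is perfect on $[W/G]$ and $u$ is the universal quasimap. Restriction to the main curve shows that it is additive, with $E_{\mathcal T}=\pi_*(u^*V(-x_1))$.
* The cotangent complex $\Omega$. The relative cotangent complex of $\mathrm{gl}_k$ is $\bigoplus\mathcal N_i[1]$, and that of $\mathrm{pr}$ is $\bigoplus\Omega_{\mathcal T/IX}$. The two transitivity triangles show that $\Omega$ is additive, with $E_{\mathcal T}=\Omega_{\mathcal T/IX}\oplus\tilde L\,\tilde q$.

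The functor $\mathrm{Sym}$ commutes with passing to the associated graded, and it turns sums into tensor products. So if $E$ is additive, then $\mathrm{Sym}(yE)=\bigoplus_py^p\,\mathrm{Sym}^pE$ is factorizable with $H=\mathrm{Sym}(yE_{\mathcal T})$. The proof of Theorem 5 applies in each degree in the formal variable $y$. Likewise the graded determinant $\det(E)[\operatorname{rk}E]$ is factorizable.

Index complexes give Euler class twists, their inverses, and level structures. The cotangent complex gives twists that are not treated in [ZZ]. For instance, the virtual $\chi_{-y}$-genus is the Euler characteristic of $\mathrm{Sym}(y\,\Omega[1])$. It obeys Theorem 5 with
$$H=\mathrm{Sym}\big(y\,(\Omega_{\mathcal T/IX}\oplus\tilde L\tilde q)[1]\big).$$
Up to its monomial normalization, the virtual elliptic genus of [FG] is the Euler characteristic of
$$\bigotimes_{m\ge1}\mathrm{Sym}\big(yp^{m-1}\Omega[1]\oplus y^{-1}p^m\Omega^\vee[1]\oplus p^m\Omega\oplus p^m\Omega^\vee\big).$$
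This is factorizable as a power series in $y$ and $p/y$.

## 7. The mirror complex and the $I$-function

Let $F_\gamma$ be the distinguished $\mathbb G_m$-fixed locus in the one-pointed graph space of class $\gamma$. On it the marking lies over $\infty$, and there is a base point of length $e$ at $0$. Let $N^{\rm vir}$ be its virtual normal bundle. As in [ZZ], $q$ is the character of $T_\infty\mathbb P^1$. Define
$$\hat I_\gamma=(1-q^{-1})\sum_{s=0}^{r-1}\tilde q^{\,s}\ \check{\mathrm{ev}}_*\Big(\frac{\tilde L^s\cdot\mathcal O^{\rm vir}_{F_\gamma}}{\lambda_{-1}(N^{\rm vir,\vee})}\Big)\ \in\ K(IX)\otimes\mathbb Q(\tilde q).\tag{8}$$

The band of the marking acts nontrivially on $\tilde L^s$ for $0<s<r$, so $\varpi_*$ kills those terms. The image of the term $s=0$ is by definition the function $I_\gamma$ of [ZZ]. Thus $\varpi_*\hat I_\gamma=I_\gamma$, and the next proposition completes the proof of Theorem B.

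**Proposition 6.** *We have*
$$(1-q)\hat I_\gamma=\mu_\gamma+\check{\mathrm{ev}}_*\Big(\frac{\mathcal O^{\rm vir}_{Q^+_{0,1}(\gamma)}}{1-\tilde q\tilde L}\Big).$$
*The last term is a rational function that is regular at $0$ and vanishes at $\infty$. Hence $\mu_\gamma=[(1-q)\hat I_\gamma]_+$.*

*Proof.* Put $v_j=[\check{\mathrm{ev}}_*\tilde L^j]$, computed on $\mathcal T_\gamma$. It vanishes for $j\ll0$. The local cohomology triangle gives
$$\sum_jv_j\tilde q^{\,j}=\mu_\gamma+\sum_{j\ge0}\big[\check{\mathrm{ev}}_*(\tilde L^j|_{Q^+_{0,1}(\gamma)})\big]\,\tilde q^{\,j}.$$

Some power $\tilde L^m$ descends to the coarse space of $Q^+_{0,1}(\gamma)$. Multiplication by $\tilde L^m-1$ then lowers the dimension of supports in $G$-theory, so $(\tilde L^m-1)^p$ acts as zero for some $p$. Consequently $(1-\tilde q^{\,m})^p$ times the last sum is a polynomial of degree less than $mp$. This proves the second assertion.

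It remains to show that $\sum v_j\tilde q^{\,j}=(1-q)\hat I_\gamma$. Let $\mathcal G\to\mathcal T_\gamma$ parametrize isomorphisms of the pointed coarse curve with $(\mathbb P^1,\infty)$. It is the locus in the graph space where the domain is irreducible and the marking lies over $\infty$. Its fixed locus is $F_\gamma$, with virtual normal bundle $N^{\rm vir}-T_\infty\mathbb P^1$.

By Lemma 1, $\mathcal G$ is proper over its analogue for $\mathbb P^N$. That analogue is locally $\mathbb A^N$ times an affine space with coordinates of positive degree. So, as in Lemma 4, taking the character of $\check{\mathrm{ev}}_*$ defines a $\mathbb Z[q^{\pm1}]$-linear map
$$\mathrm{ch}:G_0([\mathcal G/\mathbb G_m])\to K(IX)_{\mathbb Q}((q)).$$
The target is a $\mathbb Q(q)$-vector space, so this map extends to the localized group.

The virtual localization formula [KS] says that, in the localized group, $[\mathcal O_{\mathcal G}]$ is the pushforward of $(1-q^{-1})\,\mathcal O^{\rm vir}_{F_\gamma}/\lambda_{-1}(N^{\rm vir,\vee})$. Hence $\hat I_\gamma$ expands to $\sum_{s=0}^{r-1}\tilde q^{\,s}\,\mathrm{ch}(\tilde L^s)$.

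On the other hand, $[\mathcal G/\mathbb G_m]\to\mathcal T_\gamma$ is the bundle of affine lines obtained by removing the marking from the coarse curve. Filtering functions by their pole order at the marking gives the graded pieces $\tilde L^{-ri}$, for $i\ge0$. Moreover $\tilde L^r=q^{-1}$ on $\mathcal G$. So the coefficient of $q^l$ in $\mathrm{ch}(\tilde L^s)$ is the finite sum $\sum_{i\ge0}v_{s+rl-ri}$. Therefore $\hat I_\gamma=(1-q)^{-1}\sum_jv_j\tilde q^{\,j}$. ∎

## 8. Two computations

### 8.1. Complete intersections

The numerical condition below is the one in the genus-zero mirror theorem of Givental and Tonita [GT].

**Corollary 7.** *Let $N\ge4$, and let $X\subset\mathbb P^N$ be a smooth complete intersection of degrees $l_a\ge2$ with $\sum l_a^2\le N+1$. Take $W$ to be its affine cone. Then $M_\gamma=0$ at every wall, so*
$$\varphi_*\mathcal O_{Q^-}\cong\varphi_*\mathcal O_{Q^+}\quad\text{in }D(B\times X^n).$$
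*In particular, let $2g-2+n\ge0$ and $d>0$, and let $F=\bigotimes_i\mathrm{ev}_i^*V_i\otimes L_i^{a_i}$ with $V_i\in D(X)$. Then the derived moduli stacks satisfy*
$$H^p\big(\overline{\mathcal M}_{g,n}(X,d),F\big)\cong H^p\big(Q^{0+}_{g,n}(X,d),F\big)\qquad\text{for every }p.$$

*Proof.* In the chart (7), substitute the polynomials $s_p(\xi)$ into an equation of degree $l_a$. The coefficients of the result have degrees $0,1,\dots,l_ae$. The coefficients of degree $0$ cut out $X$.

So, locally on $X$, the structure sheaf of $\mathcal T_\gamma$ is the Koszul complex over $\mathcal O_X[b_\alpha]$ on the remaining coefficients. The degrees of the variables and of the equations add up to
$$D=(N+1)\frac{e(e+1)}2-1\qquad\text{and}\qquad D'=\sum_a\frac{l_ae(l_ae+1)}2$$
respectively. The terms of the Koszul complex are free, with generators in degrees between $0$ and $D'$. So the terms of (2) with $j<0$ vanish.

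The local cohomology of $\mathcal O_X[b_\alpha]$ along $\{b=0\}$ lives in degrees at most $-D$. So the terms with $j\ge0$ vanish if $D>D'$. Now
$$D-D'=\frac e2\Big(e\big(N+1-\sum l_a^2\big)+\big(N+1-\sum l_a\big)\Big)-1\ \ge\ \frac12\Big(2(N+1)-\sum l_a^2-\sum l_a\Big)-1.$$
If $\sum l_a(l_a-1)\ge4$, the last bracket is at least $4$. Otherwise $X$ is $\mathbb P^N$ or a quadric, and the bracket is at least $2(N+1)-6\ge4$. So $D>D'$ and $M_\gamma=0$.

The filtration (3) then has only the piece with $k=0$. For the last statement, use Theorem 5 and cross the walls $e=1,\dots,d$ in turn. ∎

### 8.2. Fractional powers are necessary

Let $W=\{z_0z_2+z_1^3=0\}\subset\mathbb A^3$. Let $G=\mathbb G_m$ act with weights $(1,1,2)$, and let $\theta$ have weight $2$. Then $X\subset\mathbb P(1,1,2)$ is a smooth curve with one orbifold point $o\cong B\mu_2$, and $\deg_XL_\theta=3$. The twisted sector of $IX$ is $B\mu_2$, and that of $\bar IX$ is a point.

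**Proposition 8.** *For this target, take $g=0$, $n=2$ and $d=e=1$. Then (1) fails, even if $\mu^{ZZ}_\beta$ is replaced by an arbitrary element of $K(\bar IX)_{\mathbb Q}[q^{\pm1}]$.*

*Proof.* Restrict to the components where $x_1$ is untwisted and $x_2$ is twisted. Tensor with $\mathrm{ev}_1^*\mathcal O(1)$ and take Euler characteristics. All classes involved are pulled back from the moduli stacks with untrivialized gerbes, so we may compute there.

*The left side.* The domain is $\mathbb P(1,2)$, with $x_1=\{\xi=0\}$ and $x_2=\infty$. The line bundle $u^*\mathcal O(1)$ has degree $1/2$. In the coordinate $\xi$, the sections $z_0,z_1$ are constants and $z_2$ is a polynomial of degree at most $1$. The equation of $W$ takes values in polynomials of degree at most $1$. All the relevant groups $H^1$ vanish.

Since $\infty$ is not a base point, $z_2$ has degree exactly $1$. The equation then becomes $z_0=z_1^3=0$. Since $x_1$ is not a base point, $z_2(0)\neq0$. Rescaling $\xi$ and the line bundle makes $z_2=\xi-1$. So the moduli stack is the complete intersection
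$$\big[\operatorname{Spec}\big(\mathbb C[z_1]/z_1^3\big)\big/\mu_2\big].$$
The group $\mu_2$ acts by the sign character on $z_1$ and on $\mathrm{ev}_1^*\mathcal O(1)$. The Euler characteristic is the dimension of the odd part of $\mathbb C[z_1]/z_1^3$, which is $1$.

*The right side.* The stack $Q^+_{0,2}(\beta)$ is empty, because a nonconstant map to $X$ has degree at least $3$. The only other term has $k=1$ and lives on $Q^+_{0,3}(0)$.

There $x_3$ must be twisted and the map is constant with value $o$. The moduli stack is $B\mu_2$, with no deformations or obstructions. The group acts trivially on $L_3$ and on classes from the twisted sector of $\bar IX$. It acts by the sign character on $\mathrm{ev}_1^*\mathcal O(1)$. So the right side is $0$. ∎

The same computation on $\mathcal T_\beta$, where now $z_2=\xi$ and $\mathcal S$ is all of $\mathcal T_\beta$, gives
$$\mu_\beta=1+\mathrm{sgn}\cdot q^{1/2}+q$$
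on the twisted sector. The middle term is killed by $\varpi_*$. In (3) it contributes exactly the missing $1$.
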